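\documentclass[11pt]{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem*{thmT}{Theorem (Temur)}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}

\title[An elementary counterexample to Horn's conjecture]{An elementary counterexample to Horn's coincidence conjecture on the four-dimensional ball}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{47H10, 54H25, 55M20}

\begin{document}

\begin{abstract}
Horn conjectured that two commuting continuous self-maps of a compact convex subset of a Banach space must agree at some point. Temur recently disproved this on an infinite-dimensional set, using an infinite system of maps between trees constructed by Oversteegen and Rogers. We give an explicit counterexample on a closed ball in $\R^4$. The verification is a short computation with complex numbers and quotes no earlier result.
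\end{abstract}

\maketitle

\section{Introduction}

Horn \cite{Horn} conjectured in 1970 that if $K$ is a nonempty compact convex subset of a Banach space and $F,G\colon K\to K$ are continuous and commute, then $F(y)=G(y)$ for some $y\in K$. He proved this for $K\subset\R$. The conjecture was disproved in September 2026 \cite[Theorem 1]{Temur}.

\begin{thmT}
There are a nonempty compact convex set $K\subset\ell^2(\Z_+;\R^2)$ and continuous maps $F,G\colon K\to K$ such that $F\circ G=G\circ F$ and $F(y)\ne G(y)$ for every $y\in K$.
\end{thmT}

\subsection*{The known proof}
Temur's proof is the only one I know of. It rests on a theorem of Oversteegen and Rogers \cite{OR80,OR82}: there are finite trees $T_n$ and continuous maps $f_n,g_n\colon T_{n+1}\to T_n$, for $n\ge0$, such that $f_n\circ g_{n+1}=g_n\circ f_{n+1}$ and $f_0,g_0$ agree nowhere. Temur extends these maps to disks by Borsuk's theorem that dendrites are absolute retracts, and then assembles them on an infinite product of disks.

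The difficulty lies in the system of trees, which also yields a tree-like continuum without the fixed point property. Hern\'andez-Guti\'errez and Hoehn \cite{HH} found a simpler system. It still requires a recursion of several pages, with six inductive conditions, on trees with exponentially many branch points.

\subsection*{What is new}
We replace all of this by one formula, and obtain a stronger statement.

\begin{theorem}\label{main}
There are continuous self-maps $F,G$ of a closed ball $B\subset\R^4$ such that $F\circ G=G\circ F$ and $F(y)\neq G(y)$ for every $y\in B$.
\end{theorem}

Temur's theorem follows at once: take for $K$ the image of $B$ under the linear isometric embedding $(z,w)\mapsto(z,w,0,0,\dots)$ of $\R^2\times\R^2$ into $\ell^2(\Z_+;\R^2)$.

Section~\ref{proof} contains the whole proof. It uses no trees, recursion, infinite products, extension theorems or algebraic topology. To my knowledge it also gives the first finite-dimensional counterexample. Section~\ref{extra} is a supplement, not needed for Theorem~\ref{main} or for Temur's theorem. There we use standard topology to carry the example to every convex set of dimension at least three.

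\subsection*{The idea}
Let $h$ be a self-map of the sphere $\partial B$ with no fixed point. If $F\colon B\to\partial B$ commutes with $h$ on $\partial B$, then $F$ and $h\circ F$ commute and never agree. So all we need is a null-homotopic self-map of the sphere that commutes with $h$.

That such maps exist for certain rotations $h$ of composite order is a classical fact about transformation groups. It underlies the periodic maps without fixed points of Conner and Floyd \cite{CF} and Kister \cite{Kister}; see also \cite[Chapter I]{Bredon}. I owe this idea to their work, although none of their results is used below. The contributions here are its application to Horn's conjecture and a choice of map whose null-homotopy can be written down and checked by hand.

\section{Proof of Theorem \ref{main}}\label{proof}

Identify $\R^4$ with $\C^2$, with the real inner product
$\langle (z,w),(z',w')\rangle=\operatorname{Re}(z\overline{z'}+w\overline{w'})$.
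Let $S$ be the unit sphere and $B$ the closed ball of radius $2$, both centered at $0$. Put $\omega=e^{2\pi i/3}$ and
\[
 h(z,w)=(-z,\ \omega w),\qquad g(z,w)=(iz,\ w^2).
\]
The map $h$ is orthogonal and fixes only $0$. The map $g$ vanishes only at $0$.

We use two families of orthogonal maps of $\R^4$. For $x\in S$, let
\[
 R_xv=v-2\langle v,x\rangle x
\]
be the reflection in the hyperplane $x^\perp$. For $0\le t\le1$, let $A_t$ fix the coordinates $\operatorname{Re}z,\operatorname{Re}w$ and rotate the $(\operatorname{Im}z,\operatorname{Im}w)$-plane through the angle $\pi t$. Thus $A_0$ is the identity and $A_1(z,w)=(\bar z,\bar w)$.

Define $P\colon B\to\C^2$ by setting, for $x\in S$,
\[
 P(rx)=
 \begin{cases}
  r\,R_x\,g(x)+(1-r)\,(0,-1), & 0\le r\le1,\\[3pt]
  R_x\,A_{r-1}\,g(x), & 1\le r\le 2.
 \end{cases}
\]
The two formulas agree at $r=1$, and the first tends to $(0,-1)$ uniformly in $x$ as $r\to0$. So $P$ is well defined and continuous.

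\medskip\noindent\textbf{Step 1: $P$ has no zero.}
For $1\le r\le2$ we have $|P(rx)|=|g(x)|\neq0$. Also $P(0)=(0,-1)$. Now let $0<r\le1$ and $x=(z,w)\in S$. With the real number $\kappa=2\langle g(x),x\rangle$,
\[
 P(rx)=\bigl(\,r(i-\kappa)z,\ \ r(w^2-\kappa w)-(1-r)\,\bigr).
\]
If $z\ne0$, the first coordinate is nonzero. If $z=0$, then $|w|=1$ and $\kappa=2\operatorname{Re}(w^2\bar w)=w+\bar w$. Hence $w^2-\kappa w=-1$, and the second coordinate equals $-1$.

\medskip\noindent\textbf{Step 2: $P$ commutes with $h$ on $\partial B$.}
Put $f(z,w)=A_1g(z,w)=(-i\bar z,\bar w^2)$. Since $\bar\omega^2=\omega$, we have $f(hx)=hf(x)$. Since $h$ is orthogonal, we have $R_{hx}\,h=h\,R_x$. So for $x\in S$,
\[
 P(2hx)=R_{hx}f(hx)=R_{hx}\,hf(x)=h\,R_xf(x)=hP(2x).
\]

\medskip\noindent\textbf{Step 3: the two maps.}
By Step 1,
\[
 F=\frac{2P}{|P|}\qquad\text{and}\qquad G=h\circ F
\]
are continuous maps from $B$ into $\partial B\subset B$. By Step 2, $F(hu)=hF(u)$ for every $u\in\partial B$. Given $y\in B$, take $u=F(y)$ to get
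\[
 F(G(y))=F(hF(y))=hF(F(y))=G(F(y)).
\]
Finally, $G(y)=hF(y)\neq F(y)$, because $F(y)\ne0$ and $h$ fixes only $0$. \qed

\begin{remark}
Here is where the formula comes from. In quaternion notation $R_xv=-xv^{-1}x$ for $x,v\in S$. So for a map $u\colon S\to S$, the map $x\mapsto R_xu(x)$ has degree $2-\deg u$. The map $u=f/|f|$ has degree $2$ and commutes with $h$, so it produces a map of degree $0$ that commutes with $h$.
\end{remark}

\section{Supplement: other convex sets}\label{extra}

\begin{theorem}\label{all}
Let $K$ be a convex subset of a normed space, of dimension at least $3$, possibly infinite. Then $K$ has two commuting continuous self-maps that agree nowhere.
\end{theorem}

This includes the infinite product of disks used in \cite{Temur}. For compact convex sets, only dimension two is left undecided by Theorem~\ref{all} and Horn's positive result.

\begin{proof}
Suppose that the closed $d$-ball has such a pair of maps and that $\dim K\ge d$. Then $K$ contains a $d$-simplex $\Delta$. Being homeomorphic to the ball, $\Delta$ has such a pair $F,G$. Being homeomorphic to $[0,1]^d$, it is the image of a retraction $\rho\colon K\to\Delta$, by Tietze's extension theorem. The maps $F\circ\rho$ and $G\circ\rho$ commute and agree nowhere. By Theorem~\ref{main} this settles the case $\dim K\ge4$, and it remains to treat the $3$-ball.

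It suffices to find a continuous map $\psi\colon S\to S$ that commutes with $h$ and omits a point $p$. Indeed, $\psi(S)$ is then compact and $h$-invariant, and it lies in the complement $C$ of a small open spherical cap about $p$. The set $C$ is a closed $3$-ball, and $\psi|_C$ and $h\circ\psi|_C$ are commuting self-maps of $C$ that agree nowhere.

Start from $\varphi(x)=F(2x)/2=R_xf(x)/|f(x)|$, with $F$ and $f$ as in Section~\ref{proof}. This is a smooth self-map of $S$ that commutes with $h$. It has degree $0$, since it extends to a map from the unit ball into $S$. The group $\Gamma=\langle h\rangle$ has order $6$, and the points with trivial stabilizer form the connected open set $\Omega=\{(z,w)\in S:zw\ne0\}$. By Sard's theorem, $\varphi$ has a regular value $p\in\Omega$. Let $Z=\varphi^{-1}(p)=\{x_1,\dots,x_m\}$. If $Z$ is empty, take $\psi=\varphi$.

Otherwise, note that the six sets $h^kZ=\varphi^{-1}(h^kp)$ are pairwise disjoint. So $Z$ lies in $\Omega$ and injects into the $3$-manifold $\Omega/\Gamma$. Take a path in $\Omega$ through $x_1,\dots,x_m$ and project it to $\Omega/\Gamma$. By general position, deform the projection to a smooth embedded arc, keeping the $m$ marked points fixed. A closed $3$-ball neighborhood of this arc lifts to six disjoint balls $U,hU,\dots,h^5U$. By homotopy lifting, one of them, say $U$, contains $Z$ in its interior.

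Put $M=S\setminus\{hp,\dots,h^5p\}$ and $Y=M\setminus\{p\}$. Then $\varphi$ maps $(U,\partial U)$ into $(M,Y)$. Both $M$ and $Y$ are simply connected. By excision, $H_j(M,Y)$ is $0$ for $j<3$ and $\Z$ for $j=3$. The relative Hurewicz theorem \cite[Section 4.2]{Hatcher} therefore says that the Hurewicz map $\pi_3(M,Y)\to H_3(M,Y)=\Z$ is an isomorphism. It sends the class of $\varphi|_U$ to the sum of the local degrees of $\varphi$ at the points of $Z$, which is $\deg\varphi=0$. Hence $\varphi|_U$ is homotopic relative to $\partial U$ to a map $\psi_0\colon U\to Y$.

Define $\psi=h^k\circ\psi_0\circ h^{-k}$ on $h^kU$ for $0\le k\le5$, and $\psi=\varphi$ elsewhere. Then $\psi$ is continuous and commutes with $h$. Its values lie in the $h$-invariant set $Y$, so it omits $p$.
\end{proof}

\end{document}
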